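\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\SS{\mathbb{S}^{n-1}}
\def\E{\mathsf{E}}
\def\ee{\mathrm{e}}
\def\d{\mathrm{d}}
\def\ep{\varepsilon}
\def\Vol{\mathsf{Vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Beyond the Bourgain--Lindenstrauss Bound:\\ Covering and Piercing with Balls in Many Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
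We study Gr\"unbaum's problem of covering a subset of $\R^n$ by balls that have the same diameter as the set. Bourgain and Lindenstrauss showed in 1991 that $(\sqrt{3/2}+o(1))^n$ balls suffice. We prove that their bound is not optimal: for an absolute constant $\ep>0$, and all large $n$, $(\sqrt{3/2}-\ep)^n$ balls suffice. There is a similar improvement at every radius below Jung's, and in Gallai's problem of piercing pairwise intersecting balls. The proof uses the Brunn--Minkowski inequality to turn a small geometric margin into an exponential saving. The margin comes from an uncertainty principle for inner products.
\end{abstract}

\tableofcontents

\section{Introduction}

A population is scattered through $\R^n$, and no two of its members are more than two units apart. A planner knows where everyone is, and must open facilities so that each member is within one unit of some facility. On the line, one facility at the midpoint is enough. In higher dimensions there need not be a midpoint. How many facilities may the planner be forced to open? The question is due to \citet{Gru63}, and we write $g_n$ for the answer. \citet{BL91} proved that $g_n\le(\sqrt{3/2}+o(1))^n$, and as far as we know the base of that exponential has not been lowered since. \textit{Our main result is that $\sqrt{3/2}$ is not the true base: there is an $\ep>0$ such that $g_n\le(\sqrt{3/2}-\ep)^n$ for all large $n$.}

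The left panel of Figure~\ref{fig:intro} shows the difficulty in the plane. An equilateral triangle with side $2$ does not fit in a disc of radius $1$. As the dimension grows, the difficulty becomes exponential. \citet{Dan65} constructed sets that need $1.003^n$ balls, and \citet{BL91} raised the base to $1.0645$. \citet{ABP23} obtained $2/\sqrt3\approx1.1547$, and \citet{ABPR26a} reached about $1.160$ with symmetric configurations. The upper bound stayed at $\sqrt{3/2}\approx1.2247$ throughout; see \citet[Section~3.1]{Kal15} for background.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=1.25]
\draw[thick] (90:1.155) -- (210:1.155) -- (330:1.155) -- cycle;
\draw[dashed] (0,0) circle (1);
\fill (0,0) circle (.03);
\path (0,-1.75) -- (0,1.75);
\end{tikzpicture}
\qquad
\begin{tikzpicture}[scale=1.15]
\draw[dashed] (-2.12,0) circle (1.73);
\draw[dashed] (2.12,0) circle (1.73);
\draw (-2.12,0) -- (2.12,0);
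\draw[thick] (-.71,-1) -- (-.71,1);
\draw[thick] (.71,-1) -- (.71,1);
\draw[dotted,thick] (-.71,1) -- (.71,-1);
\fill (-2.12,0) circle (.04) node[below] {\footnotesize $y$};
\fill (2.12,0) circle (.04) node[below] {\footnotesize $y'$};
\fill (-.71,0) circle (.04) node[below left] {\footnotesize $m$};
\fill (.71,0) circle (.04) node[below right] {\footnotesize $m'$};
\fill (-.71,1) circle (.04) node[above right] {\footnotesize $x$};
\fill (.71,-1) circle (.04) node[below left] {\footnotesize $x'$};
\end{tikzpicture}
\caption{A set that needs more than one ball, and a schematic pair of heavy balls.}
\label{fig:intro}
\end{figure}

The right panel illustrates our approach. Suppose that every unit ball holds only a tiny fraction of the population. We consider larger balls, and call one \textit{heavy} if it holds somewhat more than that fraction. The centers of heavy balls fill a large volume, so two of them, $y$ and $y'$, are far apart. The people in these two balls are dispersed around local centers $m$ and $m'$. Now draw a person $x$ from the first ball and a person $x'$ from the second. On average the displacements $x-m$ and $x'-m'$ are orthogonal, and the requirement $\norm{x-x'}\le2$ then yields exactly the base $\sqrt{3/2}$. But the requirement applies to every pair, not only to the average pair. We show that some pair has displacements that point against each other by a definite margin, and the margin lowers the base.

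We prove three theorems. Theorem~\ref{thm:cover} is the improvement just described, stated for covering balls of any radius below $\sqrt2$. Theorem~\ref{thm:gallai} concerns Gallai's problem: how many points are needed to pierce a family of pairwise intersecting balls of arbitrary sizes? There too the known base was $\sqrt{3/2}$, and we lower it. Theorem~\ref{thm:pair} supplies the margin. It says that two sufficiently diffuse measures on the sphere must have a negatively correlated pair of points in their supports, and it may be useful elsewhere.

Our starting point is an idea that \citet{EP24} use in the theory of risk sharing. They observe that a fixed amount of padding between two sets forces one of them, through the Brunn--Minkowski inequality, to have exponentially small volume, whatever its shape. We apply the same midpoint argument to the set of heavy centers, whose shape we know nothing about. Their exponential bound on the part of a ball beyond a padded hyperplane also reappears, as the property that we require of a diffuse measure. In their model the padding is an assumption, justified by transaction costs. Here it has to be found, and most of our work goes into finding it. The resulting $\ep$ is very small, a point to which we return in Section~\ref{sec:size}.

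\section{The Setting}

\subsection{Notations and Conventions}

We write $\norm{\cdot}$ and $\ip{\cdot}{\cdot}$ for the Euclidean norm and inner product, $\SS$ for the unit sphere, and $\Vol$ for Lebesgue measure. The \textit{closed} ball with center $y$ and radius $r$ is $\B(y,r)$. Logarithms are natural. The \textit{variance} of a probability measure $\mu$ with mean $m$ is $\int\norm{x-m}^2\,\d\mu(x)$. For a random variable $Z$ and an event $N$, we let $\E[Z;N]=\E[Z\mathbf 1_N]$. Terms written $o(1)$ tend to zero as $n\to\infty$ with all other parameters fixed, uniformly over the sets and measures under consideration.

\subsection{Coverings and Piercings}

For $r>0$, let $N_n(r)$ be the least integer $N$ such that every subset of $\R^n$ of diameter at most $2$ can be covered by $N$ balls of radius $r$. Thus $g_n=N_n(1)$. Jung's theorem gives $N_n(r)=1$ when $r\ge\sqrt2$, so we restrict attention to $r<\sqrt2$. Our benchmark is
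\[
\beta(r)=\sqrt{\frac1{r^2}+\frac12}\,.
\]
This is the base that the averaging argument in the introduction delivers at radius $r$. It satisfies $\beta(1)=\sqrt{3/2}$ and $\beta(\sqrt2)=1$.

A set of points \textit{pierces} a family of balls if each ball contains one of the points. The \textit{Gallai number} $G_n$ is the least integer $G$ such that every finite family of pairwise intersecting balls of positive radii in $\R^n$ is pierced by $G$ points.

\subsection{Spread Measures}

Under the uniform measure on $\SS$, the cap $\{x:\ip xu\ge t\}$ has mass at most $\ee^{-nt^2/2}$. We need a weak form of this property, with a worse constant and for a limited range of $t$.

\begin{definition}[Spread measure]
A Borel probability measure $P$ on $\SS$ is \textit{$(K,\alpha)$-spread} if
\[
P\{x:\ip xu\ge t\}\le 2\,\ee^{-nt^2/2K}\qquad\text{for all }u\in\SS\text{ and }0\le t\le\alpha.
\]
\end{definition}

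The definition allows $P$ to have finite support. In particular, a spread measure need not have a density, and it may have atoms of mass about $\ee^{-n\alpha^2/2K}$.

\section{Main Results}

We state the results here, comment on them in Section~\ref{sec:discussion}, and prove them in Sections~\ref{sec:proofs} and~\ref{sec:remaining}.

\subsection{Covering by Balls}\label{sec:cover}

\begin{theorem}\label{thm:cover}
For every $r\in(0,\sqrt2)$ there is an $\ep>0$ such that, for all sufficiently large $n$,
\[
N_n(r)\le(\beta(r)-\ep)^n.
\]
In particular, $\limsup_{n\to\infty}g_n^{1/n}<\sqrt{3/2}$.
\end{theorem}

The theorem follows from a statement about a single ball. However the population is distributed, one facility can serve a share of it that is exponentially larger than $\beta(r)^{-n}$.

\begin{proposition}\label{prop:mass}
For every $r\in(0,\sqrt2)$ there is a number $\gamma\in(0,\log\beta(r))$ with the following property. If $n$ is sufficiently large, and $\mu$ is a probability measure on a finite subset of $\R^n$ of diameter at most $2$, then some ball of radius $r$ has $\mu$-measure at least $\ee^{-\gamma n}$.
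\end{proposition}

\begin{remark}
Gr\"unbaum's problem is related to Borsuk's, which asks only for a partition into parts of smaller diameter. For that problem, \citet{Sch88} obtained the base $\sqrt{3/2}$ as well, and \citet{ABPR26b} list recent notes that announce an exponential improvement. We know those notes only through that reference, and we claim nothing new about Borsuk's problem. A bound for partitions does not imply Theorem~\ref{thm:cover}, since a part of diameter slightly less than $2$ may itself require exponentially many unit balls.
\end{remark}

\subsection{Piercing Pairwise Intersecting Balls}\label{sec:gallai}

Unit balls intersect pairwise exactly when their centers form a set of diameter at most $2$. Piercing such balls is the same as covering their centers by unit balls, so Gallai's problem extends Gr\"unbaum's to unequal radii. \citet{ABP25} proved that $G_n\le(\sqrt{3/2}+o(1))^n$ by a reduction to the Bourgain--Lindenstrauss theorem. Their reduction, combined with Theorem~\ref{thm:cover}, gives the following.

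\begin{theorem}\label{thm:gallai}
There is an $\ep>0$ such that $G_n\le(\sqrt{3/2}-\ep)^n$ for all sufficiently large $n$.
\end{theorem}

\subsection{Negative Correlation Between Spread Measures}\label{sec:pair}

Our last result produces the pair $x,x'$ of Figure~\ref{fig:intro}.

\begin{theorem}\label{thm:pair}
For every $K\in[1,2)$ there is an $\alpha_0\in(0,1)$ with the following property. Let $0<\alpha\le\alpha_0$, and let $n$ be sufficiently large in terms of $K$ and $\alpha$. If $P$ and $Q$ are $(K,\alpha)$-spread measures on $\SS$, then there are points $x$ in the support of $P$ and $x'$ in the support of $Q$ such that
\begin{equation}\label{eq:pair}
\ip x{x'}\le-\frac{2-K}{1600}\cdot\frac{\alpha}{\sqrt{\log(1/\alpha)}}\,.
\end{equation}
\end{theorem}

What matters for us is that the margin in \eqref{eq:pair} is much larger than $\alpha^2$ when $\alpha$ is small. Arranging for our measures to be spread will cost an amount of order $\alpha^2$ in the exponent, and the margin more than repays it.

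\begin{remark}
The restriction $K<2$ is necessary. For even $n$, let $P$ and $Q$ be uniform on the unit spheres of two orthogonal subspaces of dimension $n/2$. Both measures are $(2,\alpha)$-spread, and all the inner products vanish. The proof of Proposition~\ref{prop:mass} needs Theorem~\ref{thm:pair} for some $K$ greater than $1+r^2/2$. Such a $K$ is available precisely when $r<\sqrt2$.
\end{remark}

\section{Discussion}\label{sec:discussion}

\subsection{Spherical Codes and the Role of Theorem~\ref{thm:pair}}

Theorem~\ref{thm:cover} is a statement about volumes and distances, and one may wonder why its proof involves Hermite polynomials. The next observation suggests an explanation.

\begin{proposition}\label{prop:codes}
If $C\subset\SS$ satisfies $|\ip x{x'}|\le1/3$ for all distinct $x,x'\in C$, then $|C|\le2n\,g_n$.
\end{proposition}

For such codes, the Bourgain--Lindenstrauss theorem reproduces the exponent $(3/2)^{n/2}$ of \citet{Ran55}. So any proof of Theorem~\ref{thm:cover} must also improve on Rankin's exponent. Better bounds for codes are due to \citet{Sid74} and \citet{KL78}, and they rest on positive definite kernels. We borrow that tool, together with the device of truncating at a degree proportional to $n$.

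Bounds for codes do not apply directly, because a diameter constraint limits inner products from below only, and allows points to cluster. We handle the one-sided constraint with an inequality for analytic functions on a half-plane. \citet{Bal24} also use analytic functions to deduce clustering from a lower bound on inner products, in a dimension-free setting. We handle the clustering by passing to a piece of the measure that maximizes a penalized mass, much as in the spread approximation method of \citet{KZ24}.

\subsection{On the Size of the Improvement}\label{sec:size}

We do not determine the growth rate of $g_n$. All constants in our proofs are effective, but the $\ep$ they produce is too small to be of numerical interest, and almost all of the gap between $1.160$ and $\sqrt{3/2}$ remains. What we settle is whether $\sqrt{3/2}$ is the right base in the problems of Gr\"unbaum and Gallai. It is not, and the averaging bound $\beta(r)$ is not the right base at any radius $r\in(0,\sqrt2)$.

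The main loss is in Theorem~\ref{thm:pair}, whose small constant forces us to take $\alpha$ very small. A version of that theorem with a good constant, valid for moderate $\alpha$, would feed directly into the rest of the argument.

\section{Methodology and Proofs}\label{sec:proofs}

The proof has a volumetric part and an analytic part. The volumetric part finds two heavy balls that are far apart, and shows that any margin between them improves the exponent. The analytic part is Theorem~\ref{thm:pair}. We first present the volumetric tools, and deduce the covering results from Theorem~\ref{thm:pair}. We then introduce the analytic tools and prove that theorem, without using any of the earlier results.

\subsection{Brunn--Minkowski Inequality and Heavy Balls}

Let $T\subset\R^n$ be a nonempty bounded Borel set. The set of midpoints of $T$ and $-T$ lies in the ball of radius $\frac12\operatorname{diam}T$ about the origin. The Brunn--Minkowski inequality \citep[see][]{Gar02}, applied to the closures of $T$ and $-T$, therefore gives the isodiametric inequality
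\begin{equation}\label{eq:iso}
\Vol(T)\le\Vol\big(\B(0,\tfrac12\operatorname{diam}T)\big).
\end{equation}
We also use a theorem of \citet{Rog63}. There is an absolute constant $C_0$ such that, for $n\ge9$ and $R\ge r>0$,
\begin{equation}\label{eq:rogers}
\text{a ball of radius $R$ can be covered by $C_0\,n^{5/2}(R/r)^n$ balls of radius $r$.}
\end{equation}

By Markov's inequality, the centers of the balls of radius $\sigma$ that have mass at least $q$ fill a volume of at most $\Vol(\B(0,\sigma))/q$. Our first lemma says that this bound is nearly attained for some $\sigma$.

\begin{lemma}\label{lem:heavy}
Fix $r,a>0$. There is a constant $C=C(r,a)$ for which the following holds when $n$ is large. Let $\mu$ be a probability measure on a finite set of diameter at most $2$, and let $0<q\le\ee^{-an}$. Suppose that every ball of radius $r$ has measure less than $q$. Then, for some $\sigma\in[r,C]$, the set $T=\{y:\mu(\B(y,\sigma))\ge q\}$ satisfies
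\[
\Vol(T)\ge\frac{\Vol(\B(0,\sigma))}{Cnq}\,.
\]
\end{lemma}

\begin{proof}
Let $L=\lceil4n/a\rceil$, and put $\sigma_k=r+k/n$ for $0\le k\le L$. Draw $x$ from $\mu$ and, independently, $u$ uniformly from $\B(0,1)$. The point $y_k=x+\sigma_ku$ has density
\[
p_k(y)=\frac{\mu(\B(y,\sigma_k))}{\Vol(\B(0,\sigma_k))}\,,
\]
which vanishes outside a ball of radius $\sigma_k+2$. Let $E_k$ be the event that $\mu(\B(y_k,\sigma_k))<q$. By hypothesis $\Pr(E_0)=1$. Since $\sigma_L\ge4/a$,
\[
\Pr(E_L)\le q\,(1+2/\sigma_L)^n\le\ee^{-an/2}\le\tfrac12 .
\]
Hence $\Pr(E_k\setminus E_{k+1})\ge1/(2L)$ for some $k<L$. Fix this $k$, and set $\sigma=\sigma_k+2/n$.

We have $\B(y_{k+1},\sigma_{k+1})\subseteq\B(y_k,\sigma)$. So on the event $E_k\setminus E_{k+1}$ the point $y_k$ lies in $T$, and $p_k(y_k)<q/\Vol(\B(0,\sigma_k))$. It follows that
\[
\frac1{2L}\le\frac{q\,\Vol(T)}{\Vol(\B(0,\sigma_k))}\,.
\]
The claim follows because $(\sigma/\sigma_k)^n\le\ee^{2/r}$.
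\end{proof}

The second lemma records the geometry of Figure~\ref{fig:intro}. The number $\delta$ is the margin.

\begin{lemma}\label{lem:geometry}
Let $\sigma,V>0$ and $\delta\ge0$. Suppose that $y,y',m,m'\in\R^n$ satisfy
\[
\norm{y-m}^2+V\le\sigma^2,\qquad\norm{y'-m'}^2+V\le\sigma^2,\qquad\norm{m-m'}^2+2V(1+\delta)\le4 .
\]
Then
\[
\frac{\norm{y-y'}^2}{4\sigma^2}\le\frac1V+\frac{1-\delta}2\,.
\]
\end{lemma}

\begin{proof}
Let $w=\norm{m-m'}/2$. By the triangle and Cauchy--Schwarz inequalities,
\[
\frac{\norm{y-y'}}2\le\frac w{\sqrt V}\cdot\sqrt V+\sqrt{\sigma^2-V}\le\sigma\sqrt{\frac{w^2}V+1}\,.
\]
Now use $w^2\le1-V(1+\delta)/2$.
\end{proof}

\subsection{Proof of the Results in Section~\ref{sec:cover}}

\subsubsection*{Proof of Proposition~\ref{prop:mass}}

\textit{Step 1: Parameters.} Put
\[
D=r^2,\qquad\gamma_0=\log\beta(r)=\frac12\log\Big(\frac1D+\frac12\Big),\qquad\lambda_0=\frac1{D(2+D)}\,.
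\]
The derivative of $V\mapsto\frac12\log(1/V+1/2)$ at $V=D$ is $-\lambda_0$. Since $0<D<2$, we may fix $\lambda$ and $\kappa$ with
\[
\frac1{4D}<\lambda<\kappa<\lambda_0<\frac1{2D}\,.
\]
Then $K=1/(2\lambda D)$ lies in $(1,2)$. For a small number $\theta>0$, define
\[
\gamma=\gamma_0-\frac{\lambda_0-\kappa}2\,\theta,\qquad
\gamma'=\gamma-\kappa\theta=\gamma_0-\frac{\lambda_0+\kappa}2\,\theta,
\]
\[
\alpha=\sqrt{(\kappa-\lambda)\theta},\qquad
\delta=\frac{2-K}{1600}\cdot\frac\alpha{\sqrt{\log(1/\alpha)}}\,.
\]
We fix $\theta$ so small that $\theta\le1$, $\delta<1$, $\gamma'\ge\gamma_0/2$, $\alpha$ is at most the constant $\alpha_0$ of Theorem~\ref{thm:pair}, and
\begin{align}
\ee^{2\gamma'}&>\frac1{D+\theta}+\frac12\,,\label{eq:cond1}\\
\ee^{2\gamma'}&>\frac1D+\frac{1-\delta}2\,.\label{eq:cond2}
\end{align}
Condition \eqref{eq:cond1} holds for small $\theta$ because $(\lambda_0+\kappa)/2<\lambda_0$. Condition \eqref{eq:cond2} holds for small $\theta$ because its left side is $1/D+1/2-O(\theta)$, while $\delta/\theta\to\infty$ as $\theta\to0$.

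We show that this $\gamma$ has the required property. Suppose, to the contrary, that $n$ is large and that every ball of radius $r$ has $\mu$-measure less than $\ee^{-\gamma n}$.

\medskip
\noindent\textit{Step 2: Two heavy balls that are far apart.} Apply Lemma~\ref{lem:heavy} with $a=\gamma_0/2$ and $q=\ee^{-\gamma'n}$, to obtain $\sigma$ and $T$. For $y\in T$, let $\mu_y$ be $\mu$ conditioned on $\B(y,\sigma)$. Let $T_+$ consist of those $y\in T$ for which the variance of $\mu_y$ is at least $D+\theta$, and let $T_-=T\setminus T_+$. Both sets are bounded, and they are Borel because $\mu$ has finite support. One of them has at least half the volume of $T$. By \eqref{eq:iso}, that set contains points $y$ and $y'$ with
\begin{equation}\label{eq:far}
\frac{\norm{y-y'}^2}{4\sigma^2}\ge\ee^{2\gamma'}-o(1).
\end{equation}

Suppose first that $y,y'\in T_+$. Draw $x$ and $x'$ independently from $\mu_y$ and $\mu_{y'}$, and call their means $m$ and $m'$. Taking expectations in
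\[
\norm{x-y}^2\le\sigma^2,\qquad\norm{x'-y'}^2\le\sigma^2,\qquad\norm{x-x'}^2\le4
\]
gives the hypotheses of Lemma~\ref{lem:geometry}, with $V=D+\theta$ and margin $0$. Its conclusion contradicts \eqref{eq:far} and \eqref{eq:cond1}. From now on, we assume that $y,y'\in T_-$.

\medskip
\noindent\textit{Step 3: A spread piece of each ball.} Choose $m\in\R^n$ and $V\ge D$ to maximize
\[
W(m,V)=\mu\big(\B(y,\sigma)\cap\B(m,\sqrt V)\big)\,\ee^{-n\lambda V}.
\]
A maximizer exists, because the support of $\mu$ has finitely many subsets and each nonempty one has a smallest enclosing ball. It has $V\le4$, because a ball of radius $2$ contains the whole support.

We claim that
\begin{equation}\label{eq:room}
V\ge D+D\alpha^2.
\end{equation}
The variance of $\mu_y$ is less than $D+\theta\le3$. By Markov's inequality, the ball of squared radius $D+\theta+1/n$ about the mean of $\mu_y$ has $\mu_y$-measure at least $1/(4n)$. Hence
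\[
W(m,V)\ge\frac q{4n}\,\ee^{-n\lambda(D+\theta)-\lambda}.
\]
On the other hand, \eqref{eq:rogers} and our assumption on balls of radius $r$ give
\[
W(m,V)\le C_0\,n^{5/2}(V/D)^{n/2}\,\ee^{-\gamma n}\,\ee^{-n\lambda D}.
\]
Since $q=\ee^{-\gamma n+\kappa\theta n}$, comparing the two bounds yields
\[
\alpha^2-o(1)=(\kappa-\lambda)\theta-o(1)\le\frac12\log\frac VD\le\frac{V-D}{2D}\,.
\]
This proves \eqref{eq:room} for large $n$.

Let $\nu$ be $\mu$ conditioned on $\B(y,\sigma)\cap\B(m,\sqrt V)$. The maximality of $W(m,V)$ implies that
\begin{equation}\label{eq:maximal}
\nu\big(\B(z,\sqrt U)\big)\le\ee^{-n\lambda(V-U)}\qquad\text{for all }z\in\R^n\text{ and }U\ge D.
\end{equation}
In particular $\nu(\B(m,\sqrt D))=o(1)$, by \eqref{eq:room}. Next, let $u\in\SS$ and $0\le h\le\alpha\sqrt D$. If $x\in\B(m,\sqrt V)$ and $\ip{x-m}u\ge h$, then $\norm{x-m-hu}^2\le V-h^2$. Moreover $V-h^2\ge D$ by \eqref{eq:room}. So \eqref{eq:maximal} gives
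\begin{equation}\label{eq:caps}
\nu\{x:\ip{x-m}u\ge h\}\le\ee^{-n\lambda h^2}.
\end{equation}

Construct $m'$, $V'$ and $\nu'$ in the same way from $y'$. The distances $\norm{y-m}$ and $\norm{y'-m'}$ are at most $\sigma+2$, and $\norm{m-m'}\le6$.

Let $\Gamma$ be the set of points $x$ in the support of $\nu$ such that $\norm{x-m}>\sqrt D$ and
\[
|\ip{x-m}v|\le n^{-1/4}\norm v\qquad\text{for }v=y-m\text{ and for }v=m-m'.
\]
By \eqref{eq:caps} with $h=n^{-1/4}$, we have $\nu(\Gamma)=1-o(1)\ge1/2$. Let $P$ be the law of $(x-m)/\norm{x-m}$ when $x$ is drawn from $\nu$ conditioned on $\Gamma$. For $u\in\SS$ and $0\le t\le\alpha$, inequality \eqref{eq:caps} shows that
\[
P\{\ip\cdot u\ge t\}\le2\,\nu\{x:\ip{x-m}u\ge t\sqrt D\}\le2\,\ee^{-n\lambda Dt^2}=2\,\ee^{-nt^2/2K}.
\]
Thus $P$ is $(K,\alpha)$-spread. Define $\Gamma'$ and a $(K,\alpha)$-spread measure $Q$ in the same way from $\nu'$, $m'$ and $y'$.

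\medskip
\noindent\textit{Step 4: The margin.} Theorem~\ref{thm:pair} provides $x\in\Gamma$ and $x'\in\Gamma'$ with
\[
\ip{x-m}{x'-m'}\le-\delta\,\norm{x-m}\,\norm{x'-m'}\le-\delta D.
\]
We expand three squared distances, and use the definitions of $\Gamma$ and $\Gamma'$ to control the remaining cross terms:
\begin{align*}
\sigma^2&\ge\norm{x-y}^2\ge\norm{y-m}^2+D-o(1),\\
\sigma^2&\ge\norm{x'-y'}^2\ge\norm{y'-m'}^2+D-o(1),\\
4&\ge\norm{x-x'}^2\ge\norm{m-m'}^2+2D(1+\delta)-o(1).
\end{align*}
Lemma~\ref{lem:geometry} applies with $D-o(1)$ in place of $V$, and gives
\[
\frac{\norm{y-y'}^2}{4\sigma^2}\le\frac1D+\frac{1-\delta}2+o(1).
\]
For large $n$, this contradicts \eqref{eq:far} and \eqref{eq:cond2}.\qed

\subsubsection*{Proof of Theorem~\ref{thm:cover}}

Let $X\subset\R^n$ have diameter at most $2$, and let $Z$ be a maximal $(1/n)$-separated subset of $X$. A volume comparison gives $|Z|\le(4n+1)^n$. Apply Proposition~\ref{prop:mass} repeatedly, each time to the uniform measure on the points of $Z$ that are still uncovered. Each new ball of radius $r$ covers at least a fraction $\ee^{-\gamma n}$ of those points. So $Z$ is covered after at most $1+\ee^{\gamma n}\log|Z|$ steps.

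The concentric balls of radius $r+1/n$ cover $X$. By \eqref{eq:rogers}, each of them can be covered by $C_0\,\ee^{1/r}n^{5/2}$ balls of radius $r$. Therefore $N_n(r)\le(\ee^\gamma+o(1))^n$, and $\ee^\gamma<\beta(r)$.\qed

\subsection{Mehler's Formula and an Uncertainty Principle}

For $t\in[-1,1]$ and complex $z$ with $|z|<1$, define
\begin{equation}\label{eq:M}
M_z(t)=(1-z^2)^{-n/2}\exp\Big(n\,\frac{zt-z^2}{1-z^2}\Big)=\sum_{j\ge0}h_j(t)\,z^j,
\end{equation}
where the power of $1-z^2$ is the branch equal to $1$ at $z=0$. Let $H_k$, for multi-indices $k\in\{0,1,\dots\}^n$, be the orthonormal Hermite polynomials for the standard Gaussian measure on $\R^n$. Mehler's formula \citep[Section~6.1]{AAR99}, multiplied over the coordinates, reads
\[
\sum_kz^{|k|}H_k(v)H_k(v')=(1-z^2)^{-n/2}\exp\Big(\frac{2z\ip v{v'}-z^2(\norm v^2+\norm{v'}^2)}{2(1-z^2)}\Big).
\]
Taking $v=\sqrt n\,x$ and $v'=\sqrt n\,x'$ gives
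\begin{equation}\label{eq:mehler}
h_j(\ip x{x'})=\sum_{|k|=j}H_k(\sqrt n\,x)\,H_k(\sqrt n\,x')\qquad\text{for }x,x'\in\SS.
\end{equation}

We need a crude bound on these kernels. If $|z|=w\le1/2$, then $|1-z^2|^{-1/2}\le\ee^{2w^2/3}$ and $|zt-z^2|/|1-z^2|\le\frac43(w|t|+w^2)$. Cauchy's estimate for Taylor coefficients now yields
\begin{equation}\label{eq:cauchy}
|h_j(t)|\le w^{-j}\,\ee^{2n(w|t|+w^2)}\qquad\text{for }0<w\le1/2 .
\end{equation}

The next lemma shows that the inner product of two spread measures has a rapidly decaying Fourier transform. The parameter $\rho_0$ measures how far in frequency the decay extends.

\begin{lemma}\label{lem:fourier}
For every $K\in[1,2)$ there is an $\alpha_0\in(0,1)$ with the following property. Let $0<\alpha\le\alpha_0$, and put
\[
\rho_0=\frac\alpha{20\sqrt{\log(1/\alpha)}}\,,\qquad b=\frac{2-K}4\,.
\]
Draw $x$ and $x'$ independently from $(K,\alpha)$-spread measures $P$ and $Q$, and let $t=\ip x{x'}$ and $N=\{|t|\le\alpha\}$. Then
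\[
\big|\E[\ee^{\mathrm in\xi t};N]\big|\le37n\,\ee^{-bn\xi^2}\qquad\text{for all real }\xi\text{ with }|\xi|\le\rho_0/2 .
\]
\end{lemma}

\begin{proof}
If $\alpha_0$ is small, then every $\rho\in(0,\rho_0]$ satisfies
\begin{equation}\label{eq:rho}
\rho\le1/8\qquad\text{and}\qquad64\rho^2\log(1/\rho)\le\alpha^2/4 .
\end{equation}
Fix such a $\rho$. Let $J=\lfloor60n\rho^2\rfloor$, and let $S_z(t)=\sum_{j\le J}h_j(t)z^j$ be the truncation of \eqref{eq:M}.

\medskip
\noindent\textit{Tail estimates.} Let $\Pi$ be any one of the product measures $P\otimes P$, $Q\otimes Q$ and $P\otimes Q$, and continue to write $t$ for the inner product. Conditioning on the second point gives
\begin{equation}\label{eq:tail}
\Pi\{|t|\ge\tau\}\le4\,\ee^{-n\tau^2/2K}\qquad\text{for }0\le\tau\le\alpha.
\end{equation}
Since $s\tau-\tau^2/2K\le Ks^2/2$, it follows that for $0\le s\le1$,
\begin{equation}\label{eq:laplace}
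\E_\Pi[\ee^{ns|t|};N]\le1+4\int_0^\alpha ns\,\ee^{ns\tau-n\tau^2/2K}\,\d\tau\le5n\,\ee^{Kns^2/2}.
\end{equation}

\medskip
\noindent\textit{The truncation error.} We claim that
\begin{equation}\label{eq:trunc}
\big|\E_\Pi[S_z]-\E_\Pi[M_z;N]\big|\le16n\qquad\text{whenever }|z|=\rho.
\end{equation}
On the event $N$, use \eqref{eq:cauchy} with $w=3\rho$, and then \eqref{eq:laplace} with $s=6\rho$. Since $K\le2$ and $J+1>60n\rho^2$,
\[
\E_\Pi\big[\,|M_z-S_z|;N\big]\le\sum_{j>J}3^{-j}\cdot\ee^{18n\rho^2}\cdot5n\,\ee^{36n\rho^2}\le8n\,\ee^{(54-60)n\rho^2}\le8n .
\]
Outside $N$, use \eqref{eq:cauchy} with $w=\rho^2$. Since $J+1\le2n$, condition \eqref{eq:rho} gives, for every $t\in[-1,1]$,
\[
|S_z(t)|\le2n\,\rho^{-J}\,\ee^{4n\rho^2}\le2n\,\ee^{64n\rho^2\log(1/\rho)}\le2n\,\ee^{n\alpha^2/4}.
\]
By \eqref{eq:tail}, the complement of $N$ has probability at most $4\ee^{-n\alpha^2/4}$. So it contributes at most $8n$ to $\E_\Pi[S_z]$, which proves \eqref{eq:trunc}.

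\medskip
\noindent\textit{Real $z$.} Below, $C_1$ and $C_2$ are positive absolute constants. Apply \eqref{eq:laplace} with $s=\rho/(1-\rho^2)$ to the definition \eqref{eq:M}. This gives
\begin{align*}
\E_\Pi[M_\rho;N]&\le5n\,(1-\rho^2)^{-n/2}\exp\Big(-\frac{n\rho^2}{1-\rho^2}+\frac{Kn\rho^2}{2(1-\rho^2)^2}\Big)\\
&\le5n\,\Lambda,\qquad\text{where }\Lambda=\exp\Big(\frac{(K-1)n\rho^2}2+C_1n\rho^4\Big)\ge1 .
\end{align*}
By \eqref{eq:trunc}, both $\E_{P\otimes P}[S_\rho]$ and $\E_{Q\otimes Q}[S_\rho]$ are at most $21n\Lambda$.

\medskip
\noindent\textit{Imaginary $z$.} Let $p_k$ and $q_k$ be the integrals of $H_k(\sqrt n\,x)$ against $P$ and $Q$. By \eqref{eq:mehler} and the Cauchy--Schwarz inequality,
\[
\big|\E_{P\otimes Q}[S_{\mathrm i\rho}]\big|=\Big|\sum_{|k|\le J}(\mathrm i\rho)^{|k|}p_kq_k\Big|
\le\big(\E_{P\otimes P}[S_\rho]\;\E_{Q\otimes Q}[S_\rho]\big)^{1/2}\le21n\Lambda .
\]
Using \eqref{eq:trunc} once more, we find that $|\E_{P\otimes Q}[M_{\mathrm i\rho};N]|\le37n\Lambda$. Now put $\xi=\rho/(1+\rho^2)$. Then
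\[
M_{\mathrm i\rho}(t)=(1+\rho^2)^{-n/2}\,\ee^{n\rho^2/(1+\rho^2)}\cdot\ee^{\mathrm in\xi t},
\]
and the factor in front of $\ee^{\mathrm in\xi t}$ is at least $\exp(n\rho^2/2-n\rho^4)$. Consequently
\[
\big|\E_{P\otimes Q}[\ee^{\mathrm in\xi t};N]\big|\le37n\exp\Big(-\frac{(2-K)n\rho^2}2+C_2n\rho^4\Big)\le37n\,\ee^{-bn\xi^2}.
\]
The last step uses $\xi\le\rho$, and holds once $\alpha_0$ is so small that $C_2\rho_0^2\le b$.

As $\rho$ ranges over $(0,\rho_0]$, the frequency $\xi$ takes every value in $(0,\rho_0/2]$. Negative frequencies follow by conjugation, and the case $\xi=0$ is trivial.
\end{proof}

Finally, we recall the inequality behind the classical principle that a measure on a half-line cannot have a very small Fourier transform \citep[Chapter~II]{Gar81}. Let $f$ be an entire function with $|f|\le1$ on the half-plane $\operatorname{Re}\zeta\ge0$. Then, for every $s>0$,
\begin{equation}\label{eq:poisson}
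\log|f(s)|\le\frac1\pi\int_{-\infty}^\infty\frac s{s^2+\xi^2}\,\log|f(\mathrm i\xi)|\,\d\xi .
\end{equation}

\subsection{Proof of the Result in Section~\ref{sec:pair}}

\subsubsection*{Proof of Theorem~\ref{thm:pair}}

We keep the notation of Lemma~\ref{lem:fourier}, and put $s=\rho_0/2$. Let $-\delta$ be the minimum of $\ip x{x'}$ over the supports of $P$ and $Q$, which are compact. Define
\[
f(\zeta)=\E_{P\otimes Q}\big[\ee^{-n\zeta(t+\delta)};N\big].
\]
This function is entire. Since $t+\delta\ge0$, it is bounded by $1$ on the right half-plane.

The logarithm in the integrand of \eqref{eq:poisson} is therefore nonpositive. So we may discard the range $|\xi|>s$, and replace the weight $s/(s^2+\xi^2)$ on the remaining range by its lower bound $1/(2s)$. Lemma~\ref{lem:fourier} then gives
\[
\log f(s)\le\frac1{2\pi s}\int_{-s}^s\big(\log(37n)-bn\xi^2\big)\,\d\xi=\frac{\log(37n)}\pi-\frac{bns^2}{3\pi}\,.
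\]
On the other hand, \eqref{eq:tail} shows that $|t|\le n^{-1/4}\le\alpha$ with probability at least $1/2$ when $n$ is large. Hence
\[
\log f(s)\ge-\log2-ns\,(\delta+n^{-1/4}).
\]
Together, the two bounds imply that $\delta\ge bs/(3\pi)-o(1)$. Since $3\pi<10$, for large $n$ we obtain
\[
\delta\ge\frac{bs}{10}=\frac{2-K}{1600}\cdot\frac\alpha{\sqrt{\log(1/\alpha)}}\,,
\]
which is \eqref{eq:pair}.\qed

\section{Remaining Proofs}\label{sec:remaining}

\subsection{Proof of Theorem~\ref{thm:gallai}}

The reduction to equal radii is that of \citet{ABP25}. We spell out a version of it to keep the paper self-contained. Consider a finite family of pairwise intersecting balls, normalized so that a smallest one is $\B(0,1)$.

First take a member $\B(z,R)$ with $R\ge2n$ that does not contain the origin. Then $2n\le R<\norm z\le R+1$. Some signed coordinate vector $e$ satisfies $\ip ze\ge\norm z/\sqrt n$, and so
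\[
\norm{z-2\sqrt n\,e}^2\le\norm z^2-4\norm z+4n\le(\norm z-1)^2\le R^2 .
\]
Thus all members with radius at least $2n$ are pierced by the origin and the $2n$ points $2\sqrt n\,e$.

Divide the other members into $O(n\log n)$ classes, so that the radii in each class lie in an interval $[R,(1+1/n)R]$. The centers in such a class form a set of diameter at most $2(1+1/n)R$. This set can be covered by $g_n$ balls of radius $(1+1/n)R$, and hence, by \eqref{eq:rogers}, by $O(n^{5/2})\,g_n$ balls of radius $R$. The centers of these last balls pierce the class. Therefore
\[
G_n\le2n+1+O(n^{7/2}\log n)\,g_n ,
\]
and Theorem~\ref{thm:cover} completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:codes}}

The set $X=\sqrt{3/2}\;C$ has squared diameter at most $3(1+1/3)=4$. It therefore suffices to show that a unit ball contains at most $2n$ points of $X$.

Suppose that $\B(z,1)$ contains at least two of them. Then $z\ne0$, and we put $u=z/\norm z$. If $x\in C$ and $\sqrt{3/2}\;x\in\B(z,1)$, then
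\[
\ip xu\ge\frac{\norm z^2+1/2}{2\norm z\sqrt{3/2}}\ge\frac1{\sqrt3}\,.
\]
No such $x$ equals $u$, since its inner product with another such point would exceed $1/3$. So the projections of these points onto $u^\perp$ are nonzero, and their pairwise inner products are at most $1/3-1/3=0$. A space of dimension $n-1$ contains at most $2(n-1)$ nonzero vectors with pairwise nonpositive inner products \citep{Ran55}.\qed

\begin{thebibliography}{99}

\bibitem[Andrews et~al.(1999)]{AAR99}
G.~E. Andrews, R.~Askey and R.~Roy. \textit{Special Functions}. Cambridge University Press, 1999.

\bibitem[Arman et~al.(2023)]{ABP23}
A.~Arman, A.~Bondarenko and A.~Prymak. Convex bodies of constant width with exponential illumination number. arXiv:2304.10418, 2023.

\bibitem[Arman et~al.(2025)]{ABP25}
A.~Arman, A.~Bondarenko and A.~Prymak. On a Gallai-type problem and illumination of spiky balls and cap bodies. \textit{Mathematika} 71, 2025.

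\bibitem[Arman et~al.(2026a)]{ABPR26a}
A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko. On Gr\"unbaum's problem for symmetric configurations. arXiv:2607.22032, 2026.

\bibitem[Arman et~al.(2026b)]{ABPR26b}
A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko. Borsuk number in four dimensions is at most seven. arXiv:2610.39078, 2026.

\bibitem[Balister et~al.(2024)]{Bal24}
P.~Balister, B.~Bollob\'as, M.~Campos, S.~Griffiths, E.~Hurley, R.~Morris, J.~Sahasrabudhe and M.~Tiba. Upper bounds for multicolour Ramsey numbers. arXiv:2410.17197, 2024.

\bibitem[Bourgain and Lindenstrauss(1991)]{BL91}
J.~Bourgain and J.~Lindenstrauss. On covering a set in $\R^N$ by balls of the same diameter. In \textit{Geometric Aspects of Functional Analysis}, Lecture Notes in Mathematics 1469, 138--144. Springer, 1991.

\bibitem[Danzer(1965)]{Dan65}
L.~Danzer. On the $k$-th diameter in $E^d$ and a problem of Gr\"unbaum. In \textit{Proceedings of the Colloquium on Convexity}, Copenhagen, 1965.

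\bibitem[Echenique and Pourbabaee(2024)]{EP24}
F.~Echenique and F.~Pourbabaee. Individual and collective welfare in risk sharing with many states. arXiv preprint, 2024.

\bibitem[Gardner(2002)]{Gar02}
R.~J. Gardner. The Brunn--Minkowski inequality. \textit{Bulletin of the American Mathematical Society} 39, 355--405, 2002.

\bibitem[Garnett(1981)]{Gar81}
J.~B. Garnett. \textit{Bounded Analytic Functions}. Academic Press, 1981.

\bibitem[Gr\"unbaum(1963)]{Gru63}
B.~Gr\"unbaum. Borsuk's problem and related questions. In \textit{Convexity}, Proceedings of Symposia in Pure Mathematics 7, 271--284. American Mathematical Society, 1963.

\bibitem[Kabatiansky and Levenshtein(1978)]{KL78}
G.~A. Kabatiansky and V.~I. Levenshtein. Bounds for packings on a sphere and in space. \textit{Problems of Information Transmission} 14, 1--17, 1978.

\bibitem[Kalai(2015)]{Kal15}
G.~Kalai. Some old and new problems in combinatorial geometry I: around Borsuk's problem. In \textit{Surveys in Combinatorics 2015}, 147--174. Cambridge University Press, 2015.

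\bibitem[Kupavskii and Zakharov(2024)]{KZ24}
A.~Kupavskii and D.~Zakharov. Spread approximations for forbidden intersections problems. \textit{Advances in Mathematics} 445, 2024.

\bibitem[Rankin(1955)]{Ran55}
R.~A. Rankin. The closest packing of spherical caps in $n$ dimensions. \textit{Proceedings of the Glasgow Mathematical Association} 2, 139--144, 1955.

\bibitem[Rogers(1963)]{Rog63}
C.~A. Rogers. Covering a sphere with spheres. \textit{Mathematika} 10, 157--164, 1963.

\bibitem[Schramm(1988)]{Sch88}
O.~Schramm. Illuminating sets of constant width. \textit{Mathematika} 35, 180--189, 1988.

\bibitem[Sidelnikov(1974)]{Sid74}
V.~M. Sidelnikov. New bounds for densest packing of spheres in $n$-dimensional Euclidean space. \textit{Mathematics of the USSR-Sbornik} 24, 147--157, 1974.

\end{thebibliography}
\end{document}
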